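\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vN}{vN}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\II}{II}
\DeclareMathOperator{\III}{III}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}

\title{Stability of Kazhdan lattices and the generic von Neumann algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that cocompact lattices in sufficiently thick affine buildings of dimension at least seven are flexibly stable, with a linear rate, in all tracial von Neumann algebras and in permutations. As an application we obtain a $\II_1$ factor with property (T) whose embeddings into ultraproducts can always be lifted. This factor is contained, with expectation, in the generic von Neumann algebra.
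\end{abstract}

\maketitle

\section{Introduction}

Fix a separable infinite dimensional Hilbert space $\cH$, and write $\vN(\cH)$ for the set of von Neumann algebras acting on it. The Effros--Mar\'echal topology makes $\vN(\cH)$ a Polish space, so one can speak of the \emph{generic} von Neumann algebra. Sasyk and T\"ornquist \cite[\S4.1]{ST} proposed to study it as part of the classification problem for factors. Haagerup and Winsl\o w \cite{HW2} had shown that it is a factor of type $\III_1$, and that it is injective exactly when Connes' embedding conjecture holds. The conjecture is false \cite{MIP}, but this does not say which non-injective algebras the generic factor contains. An open subset of $\vN(\cH)$ can only prescribe that finitely many relations hold approximately. To find a given subalgebra, one has to correct approximate solutions to exact ones.

For the relations of a group this is the \emph{stability problem}. Let $G=\langle S\mid\mathcal R\rangle$ be finitely presented and let $(M,\tau)$ be a tracial von Neumann algebra. The \emph{defect} of a map $a:S\to\mathcal U(M)$ is $\max_{w\in\mathcal R}\|w(a)-1\|_2$. One asks whether a map of small defect is close to a representation. Becker and Lubotzky \cite{BL} showed that for an infinite residually finite group with property (T) this fails, both for unitary matrices and for permutations. They proposed \emph{flexible} stability, in which the dimension may change slightly. To our knowledge, no such group has been shown to be flexibly stable in either sense. Stability of Kazhdan groups has instead served as a hypothesis in conditional constructions of non-sofic and non-hyperlinear groups \cite{BB,Do,GT}.

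The closest positive results concern lattices in $p$-adic groups. De Chiffre, Glebsky, Lubotzky and Thom \cite{DGLT} derived their stability for the unnormalized Frobenius norm from Garland's vanishing theorem \cite{Ga}. That argument needs a submultiplicative norm, which $\|\cdot\|_2$ is not (see \cite[\S7]{FW}). Cosystolic expansion \cite{KKL,EK,DD2} corrects approximate cocycles with values in a group carrying the discrete metric. Its analogue for the Hamming metric is a form of permutation stability \cite{DM,CL}. Recently Alekseev, Liu and Thom \cite{ALT} constructed a non-hyperlinear group by another route, through the commutants of approximate representations of Kazhdan groups.

We prove stability for these lattices when the rank and the residue field are large. The \emph{rank} of a building is its number of vertex types.

\begin{theorem}\label{main}
For every $r\ge8$ there is $q_0$ with the following property. Let $\Delta$ be a building of irreducible affine type and rank $r$ in which every panel lies in $q+1$ chambers, where $q\ge q_0$. Let $G=\langle S\mid\mathcal R\rangle$ act on $\Delta$ preserving types, with finite stabilizers and finitely many orbits of chambers. Then there is a constant $C$ such that for every tracial von Neumann algebra $M$ and every $a:S\to\mathcal U(M)$ of defect $\eps$, there are a projection $p\in M\bar\otimes\cB(\ell^2)$ of finite trace and a homomorphism $\pi:G\to\mathcal U(p(M\bar\otimes\cB(\ell^2))p)$ with
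$$\|\pi(s)-a(s)\otimes e_{11}\|_2\le C\eps\qquad(s\in S).$$
\end{theorem}

The theorem applies to every cocompact lattice in $\SL_n(\Q_p)$, $n\ge8$, or in $\Sp_{2n}(\Q_p)$, $n\ge7$, once $p$ is large in terms of $n$. It also applies to their finite extensions. All groups $G$ as in the theorem have property (T), after increasing $q_0$ \cite{DJ}.

\begin{theorem}\label{finite}
Let $G$ be as in Theorem \ref{main}. There is $C$ such that the following hold.
\begin{enumerate}
\item[(a)] If $a:S\to\mathcal U(M_n(\C))$ has defect $\eps$, then $G$ has a unitary representation $\pi$ of dimension between $n$ and $(1+C\eps^2)n$ with $\|\pi(s)-a(s)\oplus1\|_2\le C\eps$ for $s\in S$.
\item[(b)] Let $(a_s)_{s\in S}$ be permutations of $\{1,\dots,n\}$ such that each relator moves at most $\eps n$ points. Then $G$ acts on a superset of size at most $(1+C\eps)n$ so that each $s\in S$ agrees with $a_s$ at all but $C\eps n$ points.
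\end{enumerate}
\end{theorem}

We then return to von Neumann algebras.

\begin{theorem}\label{factor}
There is a separable $\II_1$ factor $N$ with property (T) such that:
\begin{enumerate}
\item[(a)] Every unital embedding of $N$ into an ultraproduct $\prod_\omega M_j$ of $\II_1$ factors is induced by unital embeddings of $N$ into amplifications $M_j^{t_j}$ with $t_j\to1$.
\item[(b)] For all $M$ in a dense open subset of $\vN(\cH)$, some corner of $M\bar\otimes\cB(\ell^2)$ contains $N$ as the range of a faithful normal conditional expectation.
\end{enumerate}
In particular, the generic von Neumann algebra contains $N$ with expectation, and every existentially closed $\II_1$ factor contains $N$.
\end{theorem}

The factor $N$ is a twisted group factor of a lattice in $\Sp_{2n}(\Q_p)$. Among factors that embed into the ultrapower of the hyperfinite factor, lifting properties of this kind characterize hyperfiniteness \cite{AK}.

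To prove Theorem \ref{main} we view an approximate representation as a connection of small curvature on $\Delta$. We replace the fibre at each vertex by the space of almost flat sections over its link, and show that this halves the curvature. The method is a non-linear form of Garland's. It uses cones as in \cite{Gr,LMM}, sampling between types as in \cite{DD1}, and Connes' random choice of a spectral threshold \cite{Co}. Defining a corrected representation on a spectral subspace goes back, for amenable groups, to \cite{GH,DOT}.

Section 2 contains background on buildings and connections. The improvement of a connection is carried out in \S3, and the theorems are deduced in \S4. We close with some open problems in \S5.

\section{Buildings and connections}

\subsection{Modules}
Fix $(M,\tau)$ and let $\Tr$ be the trace of $M\bar\otimes\cB(\ell^2)$. A \emph{module} is a right Hilbert $M$-module $p(\ell^2\otimes L^2M)$ with $\Tr p<\infty$. Operators between modules are bounded and commute with $M$. We write $|x|^2=x^*x$ and $\|x\|_2^2=\Tr|x|^2$, and $\|x\|$ for the operator norm.

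The \emph{rounding} of $x$ is the partial isometry $x|x|^{-1}1_{(1/2,\infty)}(|x|)$. It differs from $x$ by at most $\|x^*x-1\|_2$ in $2$-norm, and rounding commutes with adjoints.

Given self-adjoint $A,B$ and an operator $V$ between their modules, there is a finite measure $\nu$ on $\R^2$ such that
\begin{equation}\label{joint}
\|\phi(A)V-V\psi(B)\|_2^2=\int|\phi(s)-\psi(t)|^2\,d\nu(s,t)
\end{equation}
for all bounded Borel functions $\phi,\psi$. It is the joint spectral measure of left multiplication by $A$ and right multiplication by $B$ at the vector $V$.

\subsection{Buildings}
Let $\Delta$ and $G$ be as in Theorem \ref{main}; see \cite{AB} for the terminology. Let $\Sigma$ be the set of types. For $J\subset\Sigma$ write $c_J$ for the face of type $J$ of a chamber $c$, and $\Delta^J$ for the subcomplex spanned by the vertices with types in $J$. If $|J|\ge3$, then $\Delta^J$ is simply connected \cite{Bj}. The chambers containing a nonempty face form a spherical building. Its diameter is at most some $\ell=\ell(r)$.

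We write $\lesssim$ for an inequality up to a constant that depends only on $r$. Such constants never depend on $q$, $G$ or $M$.

We average $G$-invariant functions of a chamber by giving the orbit of $c$ a weight proportional to $1/|G_c|$. Conditioning on a nonempty face then means averaging uniformly over the chambers that contain it. If $X$ is an operator attached to the random chamber, then $X=O(t)$ means $\E\|X\|_2^2\lesssim t^2$. In an operator inequality, $O(t)$ stands for a self-adjoint term. Terms $O(t)$ remain $O(t)$ after averaging and after multiplication by operators of norm $\lesssim1$.

\begin{lemma}[Sampling]\label{sampling}
There is $\lambda\lesssim q^{-1/2\ell}$ with the following property. Let $K,I,J\subset\Sigma$ be disjoint with $K\neq\emptyset$, and let $c$ be a uniform chamber containing a given face of type $K$. If $\phi(c)$ takes values in a Hilbert space and depends only on $c_I$, then
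$$\E\big\|\E[\phi\mid c_J]-\E\phi\big\|^2\le\lambda^2\,\E\|\phi\|^2.$$
\end{lemma}

\begin{proof}
Work in the residue of the given face. Let $T_w$ be the average over the chambers at Weyl distance $w$, and let $P_X$ be the average over residues of type $X$. Then $T_wT_s=T_{ws}$ if $ws$ is longer than $w$, and $T_wT_s=(1-q^{-1})T_w+q^{-1}T_{ws}$ otherwise. Also $P_X$ is the average of the $T_w$, $w\in W_X$, with weights $q^{\mathrm{length}(w)}$. So, up to an error of norm $\lesssim1/q$, we have $T_wP_X=T_{w'}$, where $w'$ is the longest element of $wW_X$.

Take $X=\Sigma\setminus(K\cup I)$ and $Y=\Sigma\setminus(K\cup J)$. Their union is $\Sigma\setminus K$, so alternating the two operations reaches the longest element. Hence $\|(P_XP_Y)^\ell-\E\|\lesssim1/q$. The left side equals $\|P_XP_Y-\E\|^{2\ell-1}$.
\end{proof}

Now fix $T\subset\Sigma$ with $|T|=4$. Let $\sigma$ be a nonempty face with no type in $T$, and let $L_\sigma$ be the set of vertices in its link with type in $T$. We give $L_\sigma$ the law of the vertex of a uniform type in $T$ of a uniform chamber containing $\sigma$.

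The \emph{walk} on $L_\sigma$ moves from $w$ as follows. It chooses a uniform chamber containing $\sigma$ and $w$, and then one of the three other $T$-vertices of that chamber. Let $P$ be its Markov operator, and let $p_j$ be the density of its $j$-step transition law. On functions of mean zero that depend only on the type, $P=-1/3$. On functions with mean zero on each type, $\|P\|\le\lambda$ by Lemma \ref{sampling}. Therefore
\begin{equation}\label{gap}
-1/3\le P\le\lambda\quad\text{on functions of mean zero,}
\end{equation}
provided $\lambda\le1/3$. Moreover, there is $k=k(r)$ such that for large $q$
\begin{equation}\label{mix}
|p_j-1|\le1/100\quad\text{everywhere, for all }j\ge k.
\end{equation}
Indeed, the types mix at rate $3^{-j}$. Given the sequence of types, the $j$-step operator is within $\lambda^j$ of the mean, and the residue has $\lesssim q^\ell$ chambers.

\subsection{Connections}
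A \emph{connection} on $\Delta^J$ consists of the following data:
\begin{itemize}
\item modules $E_v$ for the vertices $v$, with unitaries $g:E_v\to E_{gv}$ that define an action of $G$;
\item contractions $u_{vw}:E_w\to E_v$ for adjacent $v,w$, which are $G$-equivariant and satisfy $u_{wv}=u_{vw}^*$.
\end{itemize}
We put $u_{vv}=1$. For a vertex $z$ of $c_J$ let
$$\kappa(c,z)=\sum_{y,y'\in c_J}|u_{y'y}u_{yz}-u_{y'z}|^2,$$
an operator on $E_z$. The \emph{curvature} $\delta$ is defined by $\delta^2=\E\sum_{z\in c_J}\Tr\kappa(c,z)$. The terms with $y'=z$ measure how far the $u_{yz}$ are from being unitary. Thus rounding all $u_{vw}$ changes them by $O(\delta)$. The same holds if we start from operators of norm $\lesssim1$ instead of contractions.

Fix a chamber and take a vertex $v_0$ of it as base point of $\Delta^J$. For each $s\in S$ fix a path in $\Delta^J$ from $sv_0$ to $v_0$. The \emph{holonomy} is the family of operators $b(s)$ on $E_{v_0}$ obtained by applying $s$ and then transporting along this path.

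Call two families $b,b'$ on modules $E,E'$ \emph{$t$-close} if there is a partial isometry $\phi:E\to E'$ for which $\phi^*\phi-1$, $\phi\phi^*-1$ and all $\phi b(s)-b'(s)\phi$ have $2$-norm at most $t$. In the next lemma $C_G$ may depend on $G$, on $\Delta$ and on the choices just made, but not on $M$.

\begin{lemma}\label{dictionary}
Let $J,J'\subset\Sigma$ be disjoint sets of size at least $3$.
\begin{enumerate}
\item[(a)] The holonomy of a connection on $\Delta^J$ of curvature $\delta$ is unitary and satisfies $\mathcal R$, up to errors of $2$-norm at most $C_G\delta$.
\item[(b)] If connections on $\Delta^J$ and $\Delta^{J'}$ extend to a connection on $\Delta^{J\cup J'}$ of curvature $\delta$, then their holonomies are $C_G\delta$-close.
\item[(c)] If $a:S\to\mathcal U(M)$ has defect $\eps$, there is a connection on $\Delta^J$ of curvature at most $C_G\eps$ whose holonomy is $C_G\eps$-close to $a$.
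\end{enumerate}
\end{lemma}

\begin{proof}
There are finitely many orbits, so the error on each triangle and edge is at most $C_G\delta$. Parts (a) and (b) follow by filling finitely many loops with triangles. In (b), $\phi$ is the rounded transport between the two base points.

For (c), extend $a$ to $G$ using a fixed word for each element, and replace $a(g)$ by $\frac12(a(g)+a(g^{-1})^*)$. We write $\approx$ for equality up to a multiple of $\eps$ that depends only on the group elements and vertices involved. Choose a representative $\bar v$ in each orbit of vertices, and let $G(v)=\{g:g\bar v=v\}$. The group $G$ permutes the modules $\ell^2(G(v))\otimes L^2M$. For equal or adjacent $v,w$, the matrix
$$K_{vw}=\big(|G(v)||G(w)|\big)^{-1/2}\big(a(g^{-1}h)\big)_{g\in G(v),\,h\in G(w)}$$
is an equivariant contraction with $K_{vw}^*=K_{wv}$.

Let $\phi_v$ be the column $|G(v)|^{-1/2}(a(g^{-1}))_{g\in G(v)}$. Then
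$$\phi_v^*\phi_v\approx1,\qquad K_{vw}\approx\phi_v\phi_w^*,\qquad g\phi_v\approx\phi_{gv}a(g).$$
So $K_{vv}$ is close to its spectral projection $p_v$ for $(1/2,1]$. Let $E_v$ be the range of $p_v$ and put $u_{vw}=p_vK_{vw}p_w$. The three relations above give both assertions, with $\phi$ the rounding of $p_{v_0}\phi_{v_0}$.
\end{proof}

\section{Improving a connection}

Fix disjoint sets $T,T'\subset\Sigma$ of size $4$. This section proves the following.

\begin{proposition}\label{improve}
Suppose $q\ge q_0(r)$. For every connection on $\Delta^T$ of curvature $\delta$ there is a connection on $\Delta^{T'}$ of curvature at most $\delta/2$, such that the two extend to a connection on $\Delta^{T\cup T'}$ of curvature $\lesssim\delta$.
\end{proposition}

After rounding we may assume that each $u_{yz}$ is a partial isometry. Then
\begin{equation}\label{proj}
1-u_{yz}^*u_{yz}\le\kappa(c,z)\qquad(y,z\in c_T).
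\end{equation}
Since $\kappa$ is bounded, $\kappa(c,z)=O(\delta)$. Throughout, $\sigma$ and $\sigma'$ are nonempty faces of the random chamber with types in $T'$. We write $\delta_\sigma^2=\E[\sum_z\Tr\kappa(c,z)\mid\sigma]$.

\subsection{Cones}
Fix $\sigma$, a chamber $c_0\supset\sigma$, and a $T$-vertex $z_0$ of $c_0$. All galleries in this subsection consist of chambers containing $\sigma$. Order the set $T$.

Let $\gamma=(c_0,\dots,c_l)$ be a gallery whose steps have types $s_1,\dots,s_l$. For $i\ge1$ let $z_i$ be the vertex of $c_i$ whose type is the first element of $T\setminus\{s_i\}$. It also lies in $c_{i-1}$. Put
$$U_i=u_{z_iz_{i-1}}\cdots u_{z_1z_0},\qquad e(\gamma)=\sum_{i=0}^lU_i^*\kappa(c_i,z_i)U_i.$$
Let $D=D_\sigma(c_0,z_0)$ be the sum of $\E\,e(\gamma)$ over all reduced words in the Weyl group of the residue, where $\gamma$ is a uniform minimal gallery of that type from $c_0$. Call a random chamber \emph{radial} if it is uniform on each Weyl sphere around $c_0$.

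\begin{lemma}\label{cone}
There are contractions $g_z:E_{z_0}\to E_z$, $z\in L_\sigma$, with $g_{z_0}=1$ and the following property. If $c\supset\sigma$ is radial and $z,z'$ are its vertices of two given types in $T$, then
$$\E\big(|u_{z'z}g_z-g_{z'}|^2+(1-g_z^*g_z)\big)\lesssim D.$$
If $c_0$ and $c$ are independent and uniform, then $\E\Tr D+\E\Tr(1-g_zg_z^*)\lesssim\delta_\sigma^2$.
\end{lemma}

\begin{proof}
For a $T$-vertex $z$ of the last chamber of $\gamma$ put $U_\gamma(z)=u_{zz_l}U_l$. Fix $c$, and let $D(c)$ be the sum of $e(\gamma)$ over the boundedly many minimal galleries from $c_0$ to $c$. Write $X\approx Y$ if $|X-Y|^2\lesssim D(c)$. For every initial segment $\gamma$ of one of these galleries, the definition of $\kappa$ gives:
\begin{enumerate}
\item[(i)] $u_{z'z}U_\gamma(z)\approx U_\gamma(z')$ when $z,z'$ lie in the last chamber;
\item[(ii)] $U_\gamma(z)\approx U_{\gamma^-}(z)$ when $z$ lies in the last two chambers, where $\gamma^-$ is $\gamma$ without its last step.
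\end{enumerate}

Suppose two minimal galleries to $c$ differ by a braid move. The move takes place in a residue of rank two, and all chambers of this residue share a $T$-vertex $y$. By (ii), the two transports to $y$ at the end of the move agree up to $\approx$. By (i), so do the transports to the other $T$-vertices of that chamber. From then on the two galleries apply the same contractions. Any two minimal galleries to $c$ are connected by boundedly many braid moves. Hence $U_\gamma(z)\approx U_{\gamma'}(z)$ for all such $\gamma,\gamma'$ and all $z\in c_T$.

Now choose a minimal gallery $\gamma_z$ from $c_0$ to the nearest chamber containing $z$, and put $g_z=U_{\gamma_z}(z)$. If $z\in c$, the gate property extends $\gamma_z$ to a minimal gallery to $c$ through chambers containing $z$. By (ii) and the previous paragraph, $g_z\approx U_\gamma(z)$ for every minimal $\gamma$ ending at $c$. So (i) gives $u_{z'z}g_z\approx g_{z'}$. Telescoping and \eqref{proj} give $1-g_z^*g_z\le D(c)$.

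If $c$ is uniform on a Weyl sphere, then the minimal gallery to $c$ of each reduced type is uniform. Hence $\E D(c)\le D$ for radial $c$.

Finally, if $c_0$ is uniform, so is each chamber on a uniform gallery of a given type. This bounds $\E\Tr D$. It also bounds $\E\Tr(1-g_zg_z^*)$, because $\Tr(1-g_zg_z^*)$ is at most the sum of $\Tr(1-uu^*)$ over the factors $u$ of $g_z$.
\end{proof}

\subsection{Propagation of small curvature}
The operator $D$ involves chambers far from $c_0$. We now bound it by averages over the stars of faces of $c_0$. For $\emptyset\ne J\subset T$ and $z\in c_J$, let $\kappa_{\sigma,J}(c,z)$ be the average of $\kappa(\cdot,z)$ over the chambers containing $\sigma$ and $c_J$. Thus $\kappa_{\sigma,T}=\kappa$. For $w\in c_T$ put
$$\Theta_\sigma(c,w)=\sum_{\emptyset\neq J\subset T}\ \sum_{z\in c_J}u_{zw}^*\,\kappa_{\sigma,J}(c,z)\,u_{zw}.$$
Note that $\Theta_\sigma(c,w)\ge\kappa(c,w)$.

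\begin{lemma}\label{propagate}
$D_\sigma(c,w)\lesssim\Theta_\sigma(c,w)+O(\lambda\delta)$.
\end{lemma}

\begin{proof}
We drop the subscript $\sigma$. Transport from $z$ along a path of length at most three in $c_T$ differs from direct transport by boundedly many terms of $\kappa(c,z)$. So $u_{z'z}^*\kappa(c,z')u_{z'z}\lesssim\kappa(c,z)$, and averaging gives
\begin{equation}\label{move}
u_{z'z}^*\kappa_J(c,z')u_{z'z}\lesssim\kappa_J(c,z)\qquad(z,z'\in c_J).
\end{equation}
Since $|u_{zw'}u_{w'w}-u_{zw}|^2\le\kappa(c,w)$ and the $\kappa_J$ are bounded, we also have
\begin{equation}\label{P1}
u_{w'w}^*\Theta(c,w')u_{w'w}\lesssim\Theta(c,w).
\end{equation}

Let $\tilde c$ be obtained from $c$ by resampling its vertex of type $s$, where $s$ is not a type of $\sigma$ or of $w$. We claim that
\begin{equation}\label{P2}
\E[\Theta(\tilde c,w)\mid c]\lesssim\Theta(c,w)+O(\lambda\delta).
\end{equation}
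Only the terms of $\Theta$ with $s\in J$ change. There are three kinds.

First suppose that $z$ is not of type $s$. Apply Lemma \ref{sampling} over the face $\sigma\cup c_{J\setminus s}$, with $I=\{s\}$. It gives
$$\E[\kappa_J(\tilde c,z)\mid c]=\kappa_{J\setminus s}(c,z)+O(\lambda\delta),$$
as required. This case includes the term $\kappa(\tilde c,w)$.

Next suppose that $z$ is the new vertex and that $\tilde c_J$ has another vertex $z'$. Replace $u_{zw}$ by $u_{zz'}u_{z'w}$ and use \eqref{move}. The term is then $\lesssim u_{z'w}^*\kappa_J(\tilde c,z')u_{z'w}+\kappa(\tilde c,w)$, and we are back in the first case.

Finally suppose that $J=\{s\}$. Each summand of $\kappa(\cdot,z)$ involves at most three of the four types in $T$, so it omits some type $t$. By Lemma \ref{sampling} over $\sigma\cup z$, conditioning also on the vertex of type $t$ changes its average by $O(\lambda\delta)$. Hence
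$$\kappa_{\{s\}}(\tilde c,z)\le\sum_{t\in T\setminus\{s\}}\kappa_{\{s,t\}}(\tilde c,z)+O(\lambda\delta),$$
and we are back in the second case. This proves \eqref{P2}.

Consider a gallery obtained by resampling vertices of types $s_1,\dots,s_l$ in turn, with $l\le\ell$. Each of its chambers has the same law as $c$. Applying \eqref{P2} and \eqref{P1} alternately gives
$$\E[U_i^*\Theta(c_i,z_i)U_i\mid c]\lesssim\Theta(c,w)+O(\lambda\delta).$$
A uniform minimal gallery of the same type has density at most $2^\ell$ with respect to this random gallery. Since $\kappa\le\Theta$, the lemma follows.
\end{proof}

\subsection{Almost flat sections}
Let $\cK_\sigma$ be the module of sections $w\mapsto x(w)\in E_w$ over $L_\sigma$, with the $L^2$-norm. Define a self-adjoint contraction on $\cK_\sigma$ by
$$(A_\sigma x)(w)=\E\,u_{ww'}x(w'),$$
where $w'$ is one step of the walk from $w$. An operator $x$ from a module into $\cK_\sigma$ is a family of operators $x(w)$, and $x^*x=\E_w|x(w)|^2$. For a random step $(w,w')$ we have
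\begin{equation}\label{energy}
2x^*(1-A_\sigma)x=\E|u_{ww'}x(w')-x(w)|^2+\E\,x(w')^*(1-u_{ww'}^*u_{ww'})x(w').
\end{equation}

With $k$ as in \eqref{mix}, fix $\eta_1\in(0,1/100)$ such that $1.01(1-\eta_1)^{-2k}\le2$. Let $W_\sigma$ be the spectral subspace of $A_\sigma$ for $[1-\eta_1,1]$. Let $f=f_\sigma:W_\sigma\to\cK_\sigma$ be the inclusion, and let $B=B_\sigma$ be the restriction of $A_\sigma$ to $W_\sigma$.

\begin{lemma}\label{sections}
\begin{enumerate}
\item[(a)] $\|f(w)\|^2\le2$ for all $w\in L_\sigma$.
\item[(b)] $f(w)f(w)^*\ge\frac9{10}-C D_\sigma(c,w)$ for every chamber $c$ containing $\sigma$ and $w$, where $C=C(r)$.
\item[(c)] The operators $f(w)^*f(w)-1$, $f(w)f(w)^*-1$ and $u_{ww'}f(w')-f(w)$ are $O(\delta)$, and $\E\Tr(1-B)\lesssim\delta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $A=A_\sigma$. We use kernels with respect to the probability measure on $L_\sigma$. The kernel $A^j(z,w)$ equals $p_j(z,w)$ times the mean transport along the $j$-step walks from $w$ to $z$. The spectral projection $ff^*$ has kernel $f(z)f(w)^*$. Since $ff^*\le(1-\eta_1)^{-2k}A^{2k}$, part (a) follows from \eqref{mix}.

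(b) Choose $m\ge k$ with $t^{2m-2k}(1+t)/2\le1/100$ on $[-1,1-\eta_1]$. Then $\frac12(A^{2m}+A^{2m+1})\le ff^*+\frac1{100}A^{2k}$. Put $\psi_j=A^j(\cdot,w):E_w\to\cK_\sigma$. Evaluating the kernels at $(w,w)$ gives
$$f(w)f(w)^*\ge\tfrac12\psi_m^*(\psi_m+\psi_{m+1})-\tfrac2{100}.$$
Let $g:E_w\to\cK_\sigma$ be given by Lemma \ref{cone} with $(c_0,z_0)=(c,w)$. Let $x\in E_w$ be a unit vector, and put $d^2=\langle Dx,x\rangle$.

The chambers chosen by the walk $w=w_0,w_1,\dots$ are radial, since their laws come from products of the operators $P_X$. By telescoping,
$$\E\|(u_{w_jw_{j-1}}\cdots u_{w_1w_0}-g_{w_j})x\|^2\lesssim d^2\qquad(j\le m+1).$$
With \eqref{mix} this gives $\|\psi_jx-gx\|\le\frac1{100}+Cd$ for $j=m,m+1$. We also have $\|\psi_jx\|\le1.01$ and $1-Cd^2\le\|gx\|^2\le1$. Hence
$$\langle f(w)f(w)^*x,x\rangle\ge0.95-Cd-Cd^2.$$
This implies (b) after increasing $C$.

(c) Fix $\sigma$. Write $\approx$ for equality up to an error whose mean square $2$-norm is $\lesssim\delta_\sigma^2$. By Lemma \ref{cone} we can choose $c_0$ so that
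$$u_{ww'}g_{w'}\approx g_w,\qquad g_w^*g_w\approx1,\qquad g_wg_w^*\approx1.$$
By \eqref{energy} and \eqref{proj}, $\Tr g^*(1-A)g\lesssim\delta_\sigma^2$. Therefore $ff^*g\approx g$.

Put $h(w)=g_w^*f(w)$ and $\bar h=\E h=g^*f$. We have $Af=fB$ and $g_w^*u_{ww'}\approx g_{w'}^*$. Together with (a) this gives $hB\approx Ph$. Since $B\ge1-\eta_1$, the bound \eqref{gap} forces $h\approx\bar h$. Thus
$$f(w)\approx g_wg_w^*f(w)\approx g_w\bar h.$$
It follows that $u_{ww'}f(w')\approx f(w)$ and $f(w)^*f(w)\approx\bar h^*\bar h$. The mean of $f(w)^*f(w)$ is $1$, so $f(w)^*f(w)\approx1$. Next, $\bar h\bar h^*=g^*ff^*g\approx1$, so $f(w)f(w)^*\approx1$. Finally, \eqref{energy} for $x=f$ bounds $\Tr(1-B)$. Average over $\sigma$ to obtain (c).
\end{proof}

\subsection{Restriction to a smaller link}
Let $\sigma\subsetneq\sigma'$. Keep $f=f_\sigma$ and $B=B_\sigma$, and write $A'=A_{\sigma'}$. Let $V:W_\sigma\to\cK_{\sigma'}$ be the restriction of $f$ to $L_{\sigma'}\subset L_\sigma$. By Lemma \ref{sections}(a), $\|V\|^2\le2$.

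The next lemma is the main step. It says that restriction identifies the almost flat sections over the two links, with an error that is smaller than $\delta$ by the factor $\lambda$.

\begin{lemma}\label{restrict}
We have
\begin{equation}\label{intertwine}
V^*V=1+O(\lambda\delta),\qquad A'V=VB+O(\lambda\delta).
\end{equation}
Moreover, there is $\eta=\eta(r)\in(0,\eta_1/2)$ such that, for large $q$,
\begin{equation}\label{onto}
(1-VV^*)\,1_{[1-\eta,1]}(A')=O(\lambda\delta).
\end{equation}
\end{lemma}

\begin{proof}
For the first relation, apply Lemma \ref{sampling} over $\sigma$ to $f(w)^*f(w)-1$, one type of $w$ at a time. For the second, apply it over $\sigma\cup w$ to $u_{ww'}f(w')-f(w)$, one type of $w'$ at a time. Both functions are $O(\delta)$ by Lemma \ref{sections}(c).

Let $\xi$ be the inclusion into $\cK_{\sigma'}$ of the spectral subspace of $A'$ for $[1-2\eta,1]$. Then $\|\xi(w)\|^2\le2$. We first show that for small $\eta$
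\begin{equation}\label{half}
\xi^*VV^*\xi\ge\tfrac12+O(\lambda\delta).
\end{equation}
Until \eqref{half} is proved, $\E$ is conditional on $\sigma'$ and the constants do not depend on $\eta$.

By \eqref{energy}, for vertices $y,z\in c_T$ of any two given types,
\begin{equation}\label{flat}
\E|u_{yz}\xi(z)-\xi(y)|^2\lesssim\eta.
\end{equation}
The operator $(u_{y'y}u_{yz}-u_{y'z})\xi(z)$ is a sum of three such differences, each multiplied on the left by a contraction. So $\E\,\xi(z)^*\kappa(c,z)\xi(z)\lesssim\eta$. The expectation is unchanged if $\kappa$ is replaced by $\kappa_{\sigma',J}$. By Lemma \ref{sampling} over $\sigma\cup c_J$, we have $\kappa_{\sigma,J}=\kappa_{\sigma',J}+O(\lambda\delta)$. Using \eqref{flat} once more to replace $u_{zw}\xi(w)$ by $\xi(z)$, we obtain
$$\E\,\xi(w)^*\Theta_\sigma(c,w)\xi(w)\lesssim\eta+O(\lambda\delta).$$
Put $h(w)=f(w)^*\xi(w)$ for $w\in L_{\sigma'}$. Lemma \ref{propagate} and Lemma \ref{sections}(b) now give
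\begin{equation}\label{large}
\E|h(w)|^2\ge\tfrac9{10}-C\eta+O(\lambda\delta).
\end{equation}

Next let $(w,w')$ be a random step in $L_{\sigma'}$, and consider the self-adjoint operator $\E\,h(w')^*h(w)$. By \eqref{flat}, replacing $\xi(w)$ by $u_{ww'}\xi(w')$ in $h(w)$ changes it by $\lesssim\sqrt\eta$ in operator norm. By \eqref{intertwine},
$$\E[f(w)^*u_{ww'}\mid w']=(A'V)(w')^*=Bf(w')^*+O(\lambda\delta).$$
Therefore
$$\E\,h(w')^*h(w)\ge(1-\eta_1)\E|h(w)|^2-C\sqrt\eta+O(\lambda\delta).$$
On the other hand, \eqref{gap} gives $\E\,h(w')^*h(w)\le|\E h|^2+\lambda\E|h(w)|^2$. We have $\E h=V^*\xi$. Combining these facts with \eqref{large} proves \eqref{half}, if $\eta$ and $\lambda$ are small enough. We now fix $\eta$.

Let $Z=VV^*$. Let $\phi$ be the continuous function that equals $0$ below $1-2\eta$, equals $1$ above $1-\eta$, and is affine in between. By \eqref{intertwine} and \eqref{joint}, both $Z^2-Z$ and $[Z,\phi(A')]$ are $O(\lambda\delta)$. So $Y=(1-Z)\phi(A')$ satisfies
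$$ZY=O(\lambda\delta),\qquad(1-\xi\xi^*)Y=O(\lambda\delta).$$
Put $Y_1=\xi^*Y$, so that $Z\xi Y_1=O(\lambda\delta)$. Multiply \eqref{half} by $Y_1^*$ on the left and $Y_1$ on the right, and take expected traces. Since $\|Y_1\|\lesssim1$, the Cauchy--Schwarz inequality gives
$$\tfrac12\E\|Y_1\|_2^2\lesssim\lambda\delta\,\big(\E\|Y_1\|_2^2\big)^{1/2}.$$
Thus $Y_1$ and $Y$ are $O(\lambda\delta)$, and \eqref{onto} follows.
\end{proof}

\subsection{The new connection}
We now prove Proposition \ref{improve}. For $\theta\in[\eta/2,\eta]$ put $Q_\sigma=1_{[1-\theta,1]}(A_\sigma)$, and regard it also as a projection on $W_\sigma$. We claim that $\theta$ can be chosen so that, for all pairs of types of faces $\sigma\subsetneq\sigma'$,
\begin{equation}\label{threshold}
Q_{\sigma'}V=VQ_\sigma+O(\sqrt\lambda\,\delta).
\end{equation}

Let $\nu$ be the measure in \eqref{joint} for $1-A'$, $1-B$ and $V$, averaged over $\sigma'$. By \eqref{intertwine}, $\int(s-t)^2d\nu\lesssim\lambda^2\delta^2$. By Lemma \ref{sections}(c), $\nu(t\ge\eta/4)\lesssim\delta^2$. The mean square error in \eqref{threshold} is the $\nu$-measure of the pairs $(s,t)$ separated by $\theta$.

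Choose $\theta$ uniformly. It separates $s$ and $t$ with probability $\lesssim|s-t|$. So the region $t\ge\eta/4$ contributes $\lesssim\lambda\delta^2$, by Cauchy--Schwarz. If $t<\eta/4$, separation requires $|s-t|\ge\eta/4$, so this region contributes $\lesssim\lambda^2\delta^2$. There are boundedly many pairs of types, and the claim follows.

Let $\widehat E_\sigma$ be the range of $Q_\sigma$, with inclusion $\iota_\sigma:\widehat E_\sigma\to\cK_\sigma$. Define
$$J_{\sigma'\sigma}=Q_{\sigma'}V|_{\widehat E_\sigma}:\widehat E_\sigma\to\widehat E_{\sigma'}.$$
Write $\approx$ for equality up to $O(\sqrt\lambda\,\delta)$. By \eqref{intertwine}, \eqref{onto} and \eqref{threshold},
\begin{equation}\label{J}
J_{\sigma'\sigma}^*J_{\sigma'\sigma}\approx1,\qquad J_{\sigma'\sigma}J_{\sigma'\sigma}^*\approx1,\qquad\iota_{\sigma'}(w)J_{\sigma'\sigma}\approx\iota_\sigma(w),
\end{equation}
where $w$ is a $T$-vertex of the random chamber. For $\sigma\subsetneq\sigma'\subsetneq\sigma''$ the last relation gives
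$$\iota_{\sigma''}(w)J_{\sigma''\sigma}\approx\iota_\sigma(w)\approx\iota_{\sigma''}(w)J_{\sigma''\sigma'}J_{\sigma'\sigma}.$$
Since $\iota_{\sigma''}$ is an isometry, $J_{\sigma''\sigma}\approx J_{\sigma''\sigma'}J_{\sigma'\sigma}$.

For an edge $\sigma=\{v,v'\}$ of $\Delta^{T'}$ put
$$\widehat u_{vv'}=J_{\sigma v}^*J_{\sigma v'}:\widehat E_{v'}\to\widehat E_v.$$
All these objects are canonically defined once $\theta$ is fixed, so they are $G$-equivariant. For every triangle $\rho$ containing $\sigma$ we have $\widehat u_{vv'}\approx J_{\rho v}^*J_{\rho v'}$. Together with \eqref{J}, this shows that the rounded operators $\widehat u_{vv'}$ form a connection of curvature $\lesssim\sqrt\lambda\,\delta$. This is at most $\delta/2$ when $q$ is large.

To join the two connections, put the rounding of $\iota_v(w):\widehat E_v\to E_w$ on each edge from a $T'$-vertex $v$ to a $T$-vertex $w$. By Lemma \ref{sections}(c), $\widehat E_v$ has mean codimension $\lesssim\delta^2$ in $W_v$. So the same lemma shows that $\iota_v(w)$ is unitary up to $O(\delta)$, and that $u_{ww'}\iota_v(w')=\iota_v(w)+O(\delta)$. By \eqref{J}, also $\iota_v(w)\widehat u_{vv'}\approx\iota_{v'}(w)$. These relations control all mixed triangles, so the joint connection has curvature $\lesssim\delta$. \qed

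\section{Proofs of the theorems}

\subsection{Theorem \ref{main}}
Let $a$ have defect $\eps$. Start with the connection on $\Delta^T$ given by Lemma \ref{dictionary}(c). Apply Proposition \ref{improve} repeatedly, exchanging $T$ and $T'$ at each step. Let $b_j$ be the holonomy at stage $j$, acting on a module $F_j$, and put $b_{-1}=a$ and $F_{-1}=L^2M$.

By Lemma \ref{dictionary}, $b_j$ is unitary and satisfies $\mathcal R$ up to $C2^{-j}\eps$, and it is $C2^{-j}\eps$-close to $b_{j-1}$. Here $C$ does not depend on $j$, $M$ or $a$.

Embed the modules $F_j$ successively in $\ell^2\otimes L^2M$, starting with $F_{-1}=e_1\otimes L^2M$. At each step, use the partial isometry that witnesses closeness to identify a submodule of $F_j$ with one of $F_{j-1}$. Place the rest of $F_j$ in a part of $\ell^2\otimes L^2M$ that has not been used. Extend the operators $b_j(s)$ by zero.

These operators, and the projections onto the $F_j$, are now uniformly bounded. Their successive differences have $2$-norm at most a constant times $2^{-j}\eps$. They therefore converge to operators $\pi(s)$ and a projection $p$. Each $\pi(s)$ is a unitary on $p$, the relators hold exactly, and summing the differences gives the required estimate. \qed

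\subsection{Theorem \ref{finite}}
In this subsection the implied constants may depend on $G$.

For (a), apply Theorem \ref{main} to $M=M_n(\C)$. We have $\|p-1\otimes e_{11}\|_2\lesssim\eps$. The rounding of $p(1\otimes e_{11})$ identifies subspaces of $\C^n$ and of the range of $p$, each of codimension $\lesssim\eps^2n$. Add the trivial representation on the remaining part of $\C^n$.

For (b), apply (a) to the permutation matrices. We obtain a representation $\pi$ on $\C^{n'}\supset\C^n$ with $n'-n\lesssim\eps n$ and
$$\sum_{i\le n}\|\pi(s)e_i-e_{a_s(i)}\|^2\lesssim\eps n.$$
Define $\Phi_0:\C^{n'}\to\C^{n'}\otimes\C^{n'}$ by $\Phi_0e_i=e_i\otimes e_i$ for $i\le n$, and $\Phi_0e_i=0$ otherwise. It intertwines $\pi(s)$ and $\pi(s)\otimes\pi(s)$ up to an error whose squared Hilbert--Schmidt norm is $\lesssim\eps n$. By property (T), the closed convex hull of its $G$-orbit contains an exact intertwiner $\Phi$ with $\|\Phi-\Phi_0\|_{HS}^2\lesssim\eps n$.

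The operator $\Phi$ is a contraction with values in the symmetric tensors. So $x\cdot y=\Phi^*(x\otimes y)$ is a $G$-invariant commutative product, and $\|x\cdot y\|\le\|x\|\|y\|$. Let $m_x$ be multiplication by $x$, and put
$$\beta(x)=\|\Phi x-x\otimes x\|+\|m_x-xx^*\|+\big|\|x\|-1\big|.$$
Then $\sum_{i\le n}\beta(e_i)^2\lesssim\eps n$. Fix a small absolute constant $c>0$, and let
$$\Omega=\{v:v\cdot v=v,\ \beta(v)\le c\}.$$
This set is $G$-invariant. We show that it gives the required action.

Call $i$ \emph{good} if $\beta(e_i)\le c/100$. All but $\lesssim\eps n$ indices are good. The vector $e_i+y$ is idempotent exactly when
$$(1-2e_ie_i^*)y=(e_i\cdot e_i-e_i)+2(m_{e_i}-e_ie_i^*)y+y\cdot y.$$
The operator $1-2e_ie_i^*$ is unitary. For good $i$, the contraction principle therefore gives a solution with $\|y\|\le2\beta(e_i)$. So there is $v_i\in\Omega$ with $\|v_i-e_i\|\le2\beta(e_i)$ and $\beta(v_i)\le20\beta(e_i)$. The $v_i$ are distinct.

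Let $v\neq v'$ in $\Omega$, and put $y=v-v'$. Then $y=2v\cdot y-y\cdot y$, so
$$(1-2vv^*)y=2(m_v-vv^*)y-y\cdot y.$$
Taking norms gives $\|y\|\ge1/2$. In particular $\Omega$ is finite. Moreover $t=\langle v,v'\rangle=\langle v\otimes v,\Phi v'\rangle$ satisfies
$$t-t^2=\langle v\otimes v,\Phi v'-v'\otimes v'\rangle.$$
Thus $t$ is near $0$ or near $1$. The second case contradicts $\|y\|\ge1/2$, so $|t|\le2|t-t^2|$.

Let $b=\max_{v'}\sum_{v\in\Omega}|\langle v,v'\rangle|^2$. By the Schur test, $b$ bounds the norm of the Gram matrix of the vectors $v\otimes v$. Hence
$$\sum_{v\ne v'}|\langle v,v'\rangle|^2\le4b\,\beta(v')^2.$$
This gives $b\le(1+c)^4+4c^2b$, and so $b\le2$.

The Gram matrix of $\Omega$ has rank at most $n'$. Its diagonal entries are at least $1/2$, and its off-diagonal part has squared Hilbert--Schmidt norm at most $8\sum_v\beta(v)^2$. Its kernel therefore has dimension at most $32\sum_v\beta(v)^2$. Let $\Omega_1$ be the set of elements of $\Omega$ other than the $v_i$. We obtain
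$$|\Omega|\le n'+C\eps n+32c^2|\Omega_1|,$$
and hence $|\Omega_1|\lesssim\eps n$.

Suppose that $i$ and $a_s(i)$ are good and that $\|\pi(s)e_i-e_{a_s(i)}\|\le1/4$. Then $\pi(s)v_i=v_{a_s(i)}$, because $\Omega$ is $1/2$-separated. This covers all but $\lesssim\eps n$ indices. Identify each good $i$ with $v_i$, and let $G$ fix the other indices. This is the required action on $\{1,\dots,n\}\sqcup\Omega_1$. \qed

\subsection{Theorem \ref{factor}}
We use two published results.
\begin{itemize}
\item For $n=7$ and arbitrarily large primes $p$, there is a cocompact lattice $\Gamma<\Sp_{2n}(\Q_p)$ with a finite central extension $1\to Z\to G\to\Gamma\to1$ that is not residually finite. This is \cite[\S5]{DGLT}, which follows an argument of Deligne.
\item If such a lattice has trivial centre, then each of its extremal traces other than $\delta_e$ comes from a finite dimensional representation \cite{BBH}.
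\end{itemize}
Take $p\ge q_0(8)$, so that Theorem \ref{main} applies to $G$. After passing to a subgroup of finite index, we may assume that $\Gamma$ has trivial centre. It is then ICC, by Borel density.

Since $\Gamma$ is residually finite, some $z_0\in Z\setminus\{e\}$ lies in every finite index subgroup of $G$. Choose a character $\chi$ of $Z$ with $\chi(z_0)\neq1$. Let $N$ be the direct summand of $L(G)$ on which $Z$ acts by $\chi$. It is a twisted group von Neumann algebra of the ICC Kazhdan group $\Gamma$, so it is a $\II_1$ factor with property (T).

\begin{lemma}\label{unique}
Every representation $\pi$ of $G$ in a tracial von Neumann algebra with $\pi|_Z=\chi$ extends to a unital embedding of $N$.
\end{lemma}

\begin{proof}
Finitely generated linear groups are residually finite, so every finite dimensional representation of $G$ is trivial on $z_0$. Hence $\pi$, acting on $L^2$, has no finite dimensional subrepresentation. The same is then true of $\pi\otimes\bar\pi$.

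The function $|\tau\circ\pi|^2$ is a coefficient of $\pi\otimes\bar\pi$ and a trace on $\Gamma$. By property (T), $\Gamma$ has only countably many finite dimensional irreducible representations. None of them can have positive weight in the extremal decomposition of this trace. So $|\tau\circ\pi|^2=\delta_e$ on $\Gamma$. Thus $\tau\circ\pi$ equals $\chi$ on $Z$ and vanishes elsewhere, which is the trace of $N$.
\end{proof}

To prove (a), lift the images of the generators of $G$ to unitaries in the $M_j$. Their defects tend to $0$ along $\omega$. Theorem \ref{main} gives nearby representations $\pi_j$ in amplifications of the $M_j$. The projection on which $\pi_j|_Z=\chi$ commutes with $\pi_j(G)$, and its trace $t_j$ tends to $1$. Cut down by it and apply Lemma \ref{unique}.

For (b) we use the description of convergence in $\vN(\cH)$ from \cite[Theorems 2.8 and 3.5]{HW1}. We have $M_j\to M$ if and only if each element of $M$ is a strong$^*$ limit of a bounded sequence from the $M_j$, and each element of $M'$ is such a limit from the $M_j'$. Unitaries can then be approximated by unitaries.

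Fix a word for each $z\in Z$. Let $\mathcal O_\eps$ be the set of $M$ for which there are a unit vector $\xi$ and unitaries $a_s\in M$, $a_s'\in M'$ with
$$\|a_s\xi-a_s'\xi\|<\eps,\qquad\|w(a)\xi-\xi\|<\eps,\qquad\|z(a)\xi-\chi(z)\xi\|<\eps$$
for all $s\in S$, $w\in\mathcal R$ and $z\in Z$. This set is open.

It is also dense. Choose unitaries $\cH\oplus L^2N\to\cH$ whose restrictions to $\cH$ converge strongly to the identity. The corresponding copies of $M\oplus N$ converge to $M$. They lie in $\mathcal O_\eps$, as the trace vector of $N$ shows.

Let $M\in\mathcal O_\eps$. Perturb the vector state of $\xi$ slightly to a faithful normal state $\varphi$. Then $\|a_s\varphi a_s^*-\varphi\|\le3\eps$, and the relations still hold up to $2\eps$ in the $\varphi$-norm. Let $\mathcal C=M\rtimes_{\sigma^\varphi}\R$ be the continuous core, with its trace and its dual action $\theta$; see \cite[Chapters X and XII]{Ta}. Let $h^{it}$ be the unitaries implementing $\sigma^\varphi$, and put $e=1_{(1,\infty)}(h)$. With the usual normalization, $\Tr(ex)=\varphi(x)$ for $x\in M$. For a unitary $u\in M$, the standard computation in the core gives
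$$\|[u,e]\|_2^2=\big\||1-\Delta_\varphi|^{1/2}u\xi_\varphi\big\|^2\le2\|u\xi_\varphi-\xi_\varphi u\|\le2\|u\varphi u^*-\varphi\|^{1/2}.$$
So the operators $ea_se$ are close to unitaries in $e\,\mathcal Ce$. The defect of these unitaries tends to $0$ with $\eps$, uniformly in $M$, and they nearly have central character $\chi$.

Fix $\eps$ small enough and replace $M$ by $M\bar\otimes\cB(\ell^2)$. As in (a), we obtain a nonzero projection $p\in\mathcal C$ of finite trace and a representation $\pi:G\to\mathcal U(p\,\mathcal Cp)$ with $\pi|_Z=\chi$.

By Takesaki duality, $\widetilde M=\mathcal C\rtimes_\theta\R$ is isomorphic to $M\bar\otimes\cB(L^2\R)$. Its standard Hilbert space is $L^2(\R,L^2\mathcal C)$. An element $x\in\mathcal C$ acts there on the left by $\zeta(t)\mapsto\theta_{-t}(x)\zeta(t)$, and on the right by $\zeta(t)\mapsto\zeta(t)x$. Take unit vectors $g_j\in L^2\R$ with supports shrinking to $0$. The vectors $t\mapsto g_j(t)p$ asymptotically commute with $p$ and with each $\pi(s)$.

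By property (T), there is a unit vector in $pL^2(\widetilde M)p$ that commutes with $\pi(G)$. It defines a normal state on $\widetilde M$ that is invariant under conjugation by $\pi(G)$. The support $p_0\le p$ of this state commutes with $\pi(G)$, and $\pi(G)p_0$ lies in its centralizer. By Lemma \ref{unique}, $\pi(G)p_0$ generates a copy of $N$. By Takesaki's theorem, this copy is the range of a faithful normal conditional expectation on $p_0\widetilde Mp_0$. This proves (b).

The generic algebra $M$ is a type $\III$ factor \cite{HW2}, so every nonzero corner of $M\bar\otimes\cB(\ell^2)$ is isomorphic to $M$. Finally, let $M$ be an existentially closed $\II_1$ factor. Then $N\subset M\bar\otimes N$ embeds into an ultrapower of $M$, so by (a) it embeds into an amplification of $M$. Since $M$ is McDuff \cite{GHS}, this amplification is isomorphic to $M$. \qed

\section{Some open problems}

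\subsection{Other lattices}
Our proof uses eight types, finite links and a small sampling constant. It says nothing about low rank, small residue fields or lattices in real Lie groups.

\begin{problem}
Does Theorem \ref{main} hold for all thick irreducible affine buildings of rank at least $4$? Is $\SL_n(\Z)$ flexibly stable for large $n$?
\end{problem}

\subsection{Subalgebras of the generic factor}
The lattice $\Gamma$ contains a free group $\mathbb F_2$, and every $2$-cocycle on $\mathbb F_2$ is trivial. So Theorem \ref{factor} also places $L(\mathbb F_2)$ in the generic von Neumann algebra, with expectation. For groups there is a complete answer to the corresponding question. By theorems of Neumann and Macintyre, a finitely generated group embeds into every existentially closed group exactly when its word problem is solvable (see \cite{Ho}).

\begin{problem}
Does the generic von Neumann algebra contain $L(\Lambda)$ with expectation for every finitely generated group $\Lambda$ with solvable word problem?
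\end{problem}

A natural first step would be a stable form of Higman's embedding theorem.

\begin{problem}
Does every finitely presented group embed into a finitely presented group that satisfies the conclusion of Theorem \ref{main}?
\end{problem}

\end{document}
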